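\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,stmaryrd,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Rc}{\mathscr{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Fl}{\mathbf{F}}
\newcommand{\Sz}{\mathbf{S}}
\newcommand{\Ar}{\mathbf{A}}
\newcommand{\Sp}{\mathbf{H}}
\newcommand{\Pk}{\mathbf{P}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\modp}{{\rm mod}(p)}

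\title{A max-flow min-cut theorem for flat chains modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the least size of a rectifiable chain modulo $p$ with a given boundary in $\R^n$ is comparable to the largest total weight of a family of spheres which link the boundary and have density at most one. The constant depends only on $n$. This gives Plateau's problem modulo $p$ a substitute for calibrations, in every dimension and codimension. It follows that spanning a boundary by meeting its linking spheres, and spanning it by a chain, require comparable areas. We also show that least areas modulo $p$ in the cubical lattice are computed, up to a dimensional factor, by a linear program of polynomial size.
\end{abstract}

\maketitle

\section{Introduction}

Plateau's problem for oriented surfaces has two sides. The currents of Federer and Fleming \cite{FF60} supply the competitors, and differential forms supply the lower bounds. A closed form of comass at most one bounds from below the mass of all currents with a given boundary, and for real coefficients the best such bound is exact \cite{Fed74}.

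Chains modulo $p$, which go back to Ziemer \cite{Zie62} and Fleming \cite{Fle66}, enlarge the class of competitors by non-orientable surfaces and by the junctions seen in soap films. Their relation with integral currents is now understood. Marchese and Stuvard \cite{MS18} studied whether an integral current modulo $p$ has an integral representative, and obtained one, with mass bounds, in dimension one. Young \cite{You18} proved this in Euclidean space in all dimensions, using uniform rectifiability.

These results do not restore the second side of the theory. A form cannot be integrated over a chain modulo $p$. Moreover, a boundary modulo $p$ has infinitely many integral representatives, and a calibration for one of them says nothing about the others. Lower bounds are therefore found case by case (see \cite{Mor87}, \cite{Law98}, and \cite{GP26} for a recent minimality proof modulo $2$). One principle is always available. If a family of spheres of complementary dimension links the boundary and is spread with density at most one, then every competitor cuts all the spheres, and its area is at least the total weight of the family. We call such a family a \emph{packing}.

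We show that this principle always detects the least area, up to a dimensional constant. For every boundary $\Gamma$ modulo $p$ in $\R^n$,
\[
\text{largest packing for }\Gamma\;\leq\;\text{least size of a filling of }\Gamma\;\leq\; C(n)\cdot\text{largest packing for }\Gamma .
\]
Size is area counted without multiplicity. It equals the mass modulo $p$ when $p=2$ or $3$, and differs from it by a factor at most $p/2$ in general. The inequalities also hold for integer coefficients. As a consequence, if a set $E$ meets the spheres which link $\Gamma$, then $\Gamma$ bounds a chain of size at most a constant times the area of $E$, whether or not $E$ itself carries a filling.

Section \ref{S2} collects the facts on currents that we need. In Section \ref{S3} we define packings, formulate two questions, and review what is known about them. Both are answered in Section \ref{S4}, by reduction to a rounding theorem in the cubical lattice which holds for every abelian coefficient group. Its proof is elementary. It also yields an approximation algorithm, and a proof of Young's theorem which avoids uniform rectifiability.

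\section{Classical results on chains and grids} \label{S2}

Throughout, $1\leq m\leq n-1$ and $k:=n-m$. Unless another dependence is indicated, $C$ denotes positive constants depending only on $n$. We allow $p\geq2$ or $p=0$, where $\Z_0=\Z$ and congruence modulo $0$ is equality. The general reference is \cite{Fed69}.

\subsection{Mass and size.}
Let $\Rc_m$ be the group of compactly supported integer rectifiable $m$-currents $T=\llbracket E,\tau,\theta\rrbracket$ in $\R^n$, with $E$ and $\theta$ Borel. We write $\M$ for the mass and $\Fl$ for the integral flat norm. Two flat chains are congruent $\modp$ if their difference is a flat limit of multiples of $p$ (see \cite[4.2.26]{Fed69}). The \emph{size modulo $p$} of $T$ is
\[
\Sz^p(T):=\Ha^m\big(\{x\in E \,\colon\, \theta(x)\not\equiv0 \ ({\rm mod}\ p)\}\big).
\]
For $p\geq2$, the mass modulo $p$ satisfies $\Sz^p\leq\M^p\leq\lfloor p/2\rfloor\,\Sz^p$.

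\subsection{Intersection numbers.}
Let $E$ be a Borel set with $\Ha^m(E)<\infty$, let $\Delta$ be a $k$-simplex, and let $f\geq0$ be a Borel function. Then
\begin{equation}\label{crofton}
\int_{\R^n} f(v)\,\#\big(E\cap(\Delta+v)\big)\,dv\leq\int_E\int_\Delta f(x-y)\,d\Ha^k(y)\,d\Ha^m(x).
\end{equation}
This follows from Fubini's theorem and \cite[2.10.25]{Fed69}, applied to the orthogonal projection along $\Delta$.

If $T\in\Rc_m$ and $Z$ is an integral polyhedral $k$-chain, then $T$ and $Z+v$ meet transversally in finitely many points for a.e. $v$. Counting these points with signs and multiplicities gives the integer $T\cdot(Z+v)$. By the boundary formula for slices (see \cite[4.3]{Fed69} and \cite{Wh99b}),
\begin{equation}\label{stokes}
\partial T=0\ \modp,\quad \partial Z=0\qquad\Longrightarrow\qquad T\cdot(Z+v)\equiv0\ ({\rm mod}\ p)\quad\text{for a.e. }v.
\end{equation}

\subsection{Cubical cochains.}
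A \emph{$j$-rectangle} is a product of $n$ compact intervals with integer endpoints, exactly $j$ of which are not points. The set of those $j$ coordinates is its \emph{direction}, and their order orients it. It is a \emph{unit cell} if its $j$ sides have length one.

Let $G$ be an abelian group. A \emph{$j$-cochain} $X$ is a $G$-valued function on the unit $j$-cells. It extends additively to cellular chains, in particular to $j$-rectangles, and $\delta X(Q):=X(\partial Q)$. We write $|X|$ for the number of cells on which $X$ does not vanish, and use the same notation on coarser grids. A \emph{filling} of a $(k+1)$-cochain $z$ is a $k$-cochain $X$ with $|X|<\infty$ and $\delta X=z$.

For a unit $k$-cell $F$, let $F^*$ be the axis-parallel unit $m$-cube orthogonal to $F$ with the same center, oriented so that $F^*\cdot F=1$. The chain $X^*:=\sum_FX(F)F^*$ has size $|X|$, and $\partial X^*$ depends only on $\delta X$. The deformation theorem, averaged over translations, takes the following form.

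\begin{theorem}[Deformation, cf. {\cite[4.2.6--4.2.9]{Fed69}}, \cite{Wh99a}]\label{deform}
For $T\in\Rc_m$ and $h>0$, set $T_{h,v}:=\sum_F\big(T\cdot(hF+v)\big)\,(hF^*+v)$, where $F$ runs over the unit $k$-cells. Then
\[
\lim_{h\to0}\ h^{-n}\int_{[0,h)^n}\Fl(T-T_{h,v})\,dv=0 .
\]
\end{theorem}

For an integral current the average is $O(h)$. The general case follows by approximation in mass, since by \eqref{crofton} the average of $\M(T_{h,v})$ is at most $C\,\M(T)$.

\section{Linking spheres modulo $p$} \label{S3}

\subsection{Definitions and the easy inequalities.}
Let $\Gamma=\partial T_0$ with $T_0\in\Rc_m$. For $m\geq2$, every flat $(m-1)$-cycle modulo $p$ has such a representative, by the cone construction. A \emph{filling} of $\Gamma$ is a current $T\in\Rc_m$ with $\partial T=\Gamma\ \modp$. We set
\[
\Ar^p(\Gamma):=\inf\{\Sz^p(T)\,\colon\, T\text{ is a filling of }\Gamma\}.
\]

A \emph{sphere} is a piecewise linear (PL) map $\sigma$ from an oriented PL $k$-sphere to $\R^n$, not necessarily injective. It defines a polyhedral cycle $[\sigma]$ and a measure $\|\sigma\|$, which is $\Ha^k$ on the image, weighted by the number of preimages. The \emph{linking number}
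\[
\Lk(\sigma+v,\Gamma):=T\cdot([\sigma]+v)\in\Z_p
\]
is defined for a.e. $v$, and by \eqref{stokes} it does not depend on the filling $T$.

A Borel set $E$ \emph{spans} $\Gamma$ if, for every sphere $\sigma$, the image of $\sigma+v$ meets $E$ for a.e. $v$ such that $\Lk(\sigma+v,\Gamma)\neq0$. Let $\Sp^p(\Gamma)$ be the infimum of $\Ha^m(E)$ over these sets. If $\Gamma$ is a smooth or polyhedral cycle, almost every translate of $\sigma$ avoids it and $\Lk$ is the usual linking number. In that case, any set which meets all the spheres linking $\Gamma$ spans it. Conditions of this type were introduced by Harrison and Pugh \cite{HP16}; see also \cite{DDG16}.

A \emph{packing} for $\Gamma$ is a finite family of spheres $\sigma_i$ and Borel functions $f_i\geq0$ on $\R^n$ such that $\Lk(\sigma_i+v,\Gamma)\neq0$ for a.e. $v\in\{f_i>0\}$, and
\begin{equation}\label{density}
\sum_i\big(f_i*\|\sigma_i\|\big)(x)\leq1\qquad\text{for every }x\in\R^n .
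\end{equation}
Thus the sphere $\sigma_i+v$ is taken with weight $f_i(v)\,dv$, and \eqref{density} bounds the density of the whole family. Its \emph{total weight} is $\sum_i\int f_i$. Let $\Pk^p(\Gamma)$ be the supremum of the total weights.

\begin{proposition}\label{weak}
One has $\Pk^p(\Gamma)\leq\Sp^p(\Gamma)\leq\Ar^p(\Gamma)$.
\end{proposition}

\begin{proof}
The set on which the multiplicity of a filling is nonzero modulo $p$ spans $\Gamma$. This gives the second inequality. Now let $E$ span $\Gamma$, with $\Ha^m(E)<\infty$. Almost every translate of a simplex of dimension less than $k$ avoids $E$. Applying \eqref{crofton} to the nondegenerate $k$-simplices of $\sigma_i$, we get $\int f_i\leq\int_Ef_i*\|\sigma_i\|\,d\Ha^m$. Sum over $i$ and use \eqref{density}.
\end{proof}

\subsection{Questions on the reverse inequalities.}

\begin{question}\label{q1}
Do packings detect the least size? That is, does $\Ar^p(\Gamma)\leq C\,\Pk^p(\Gamma)$ hold for every $\Gamma$?
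\end{question}

\begin{question}\label{q2}
Can a spanning set be replaced by a filling of comparable size? That is, does $\Ar^p(\Gamma)\leq C\,\Sp^p(\Gamma)$ hold for every $\Gamma$?
\end{question}

By Proposition \ref{weak}, a positive answer to the first question settles the second.

\subsection{Related results in the literature.}
For $m=1$, the discrete analogue of Question \ref{q1} is classical, with cuts of a graph in place of spheres. There is equality for $p=2$ by Edmonds and Johnson \cite{EJ73}, and the primal-dual method of Goemans and Williamson \cite{GW95} gives the constant $2$ for all coefficients.

These results hold in every graph, whereas in general the answer depends on the ambient space. For $k=1$ and $p=2$, the discrete question compares the number of edges needed to meet all odd cycles of a signed graph with the largest fractional packing of such cycles. The ratio is unbounded on general graphs \cite{PT94}. See also \cite{RS26} for the failure of a related homological max-flow min-cut identity.

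In Euclidean space, the closest result is the following.

\begin{theorem}[cf. {\cite[Theorems 1.1 and 1.2]{You18}}]\label{young}
Let $q\geq2$. Every cycle $A$ modulo $q$ in $\R^n$ of finite mass is congruent to an integral cycle of mass at most $C(n,q)\,\M^q(A)$.
\end{theorem}

If $A$ is polyhedral and $\tilde A$ is a representative with the same support, then this support spans the integral cycle $\Gamma=\partial\tilde A/q$. Theorem \ref{young} provides a filling for these particular spanning sets, with a constant depending on $q$. Its proof decomposes $A$ into cycles with uniformly rectifiable supports. In Question \ref{q1} there is no set to decompose: the absence of a large packing only produces a weight on $\R^n$, which may be diffuse.

\section{Main results} \label{S4}

\begin{theorem}\label{main}
The answer to Questions \ref{q1} and \ref{q2} is positive. There is a constant $C=C(n)$ such that, for all $m$, $p$ and $\Gamma$,
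\[
\Pk^p(\Gamma)\leq\Sp^p(\Gamma)\leq\Ar^p(\Gamma)\leq C\,\Pk^p(\Gamma).
\]
In particular, for $p\geq2$ the least mass modulo $p$ of a filling of $\Gamma$ lies between $\Pk^p(\Gamma)$ and $C\lfloor p/2\rfloor\,\Pk^p(\Gamma)$.
\end{theorem}

\subsection{Reduction to the lattice.}\label{ss:red}
Let $G$ be any abelian group, and let $z$ be a $(k+1)$-cochain with $\delta z=0$. We call \emph{relation} an identity between $k$-rectangles of one of the following two kinds:
\begin{itemize}
\item[$(a)$] $F-F'-F''=0$, where a coordinate hyperplane splits $F$ into $F'$ and $F''$;
\item[$(b)$] $\sum_i\varepsilon_iF_i=\partial Q$, where the $F_i$ are the $2k+2$ facets of a $(k+1)$-rectangle $Q$.
\end{itemize}
We write both as $\sum_i\varepsilon_iF_i=\partial Q$, with $\varepsilon_i=\pm1$ and with $Q=0$ in case $(a)$. Labels $g_i\in G$ are \emph{compatible} if $\sum_i\varepsilon_ig_i=z(Q)$.

A \emph{fractional filling} of $z$ assigns a number $u(F,g)\in[0,1]$ to each $k$-rectangle $F$ and each $g\in G$, in such a way that
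\begin{align}
u(F,g)+u(F,g')&\geq1&&\text{whenever }g\neq g',\label{F1}\\
u(F_j,g_j)&\leq\sum_{i\neq j}u(F_i,g_i)&&\text{for all relations, compatible labels and }j.\label{F2}
\end{align}
Its \emph{weight} is $|u|:=\sum_Fu(F,0)$, summed over the unit $k$-cells. A filling $X$ gives a fractional filling of weight $|X|$: set $u(F,g)=0$ if $X(F)=g$, and $u(F,g)=1$ otherwise. The core of the paper is the converse.

\begin{theorem}[Rounding]\label{round}
If $z$ has a fractional filling $u$ of finite weight, then it has a filling $X$ with $|X|\leq C|u|$.
\end{theorem}

We first deduce Theorem \ref{main} from it. Suppose that $z$ has a filling $X_0$, and let $\tau(z)$ be the least value of $|X|$ over its fillings. For a cellular $k$-cycle $Z$ put $\lk(Z):=X_0(Z)$, which depends only on $z$ because $Z$ is a boundary. For a PL map $f$ from a compact $k$-dimensional polyhedron to the $k$-skeleton of the lattice, and a unit $k$-cell $F$, let $N(f,F)$ be the essential supremum of $\#f^{-1}(y)$ over $y\in F$. Let $\nu(z)$ be the supremum of $\sum_i\lambda_i$ over finite families of spheres $\sigma_i$ in the $k$-skeleton and numbers $\lambda_i\geq0$ such that
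\[
\lk([\sigma_i])\neq0,\qquad\sum_i\lambda_iN(\sigma_i,F)\leq1\quad\text{for every unit $k$-cell }F.
\]

\begin{theorem}\label{lattice}
One has $\nu(z)\leq\tau(z)\leq C\nu(z)$.
\end{theorem}

\begin{proof}
Each $\sigma_i$ covers a cell in the support of any filling, so $\nu\leq\tau$. We may assume $z\neq0$, and then $\nu>0$. We use the usual duality between packings and admissible weights (compare \cite{Fug57}, \cite{ADS15}). The convex hull of the vectors $N(\sigma,\cdot)\in c_0$ with $\lk([\sigma])\neq0$ avoids the open ball of radius $1/\nu$. By the Hahn--Banach theorem, after taking absolute values, there is $\rho\in\ell^1$ with $\rho\geq0$ and $\sum_F\rho(F)=\nu$ such that
\[
\rho(\sigma)\geq1\quad\text{whenever }\lk([\sigma])\neq0,\qquad\text{where }\rho(f):=\sum_F\rho(F)N(f,F).
\]

A \emph{disc} on a $k$-rectangle $F$ is a PL map $f$ from $F$ to the $k$-skeleton which is the identity on $\partial F$. Its label is $\lk(F-f_\sharp F)$. Let $u(F,g)$ be the minimum of $1$ and the infimum of $\rho(f)$ over the discs on $F$ with label $g$. The identity discs show that $|u|\leq\nu$. Two discs on $F$ with different labels form a sphere with $\lk\neq0$, which gives \eqref{F1}.

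To check \eqref{F2}, glue the members of the relation into a PL sphere $\Sigma$. In case $(b)$ this is $\partial Q$. In case $(a)$ it is the double of $F$, with one copy split. The union of the members other than $F_j$ is a PL ball in $\Sigma$, so it is the image of $F_j$ under a PL homeomorphism fixing $\partial F_j$. Given discs $f_i$ on $F_i$ for $i\neq j$, glue them and compose with this homeomorphism. We obtain a disc $f_j$ on $F_j$ with
\[
\rho(f_j)\leq\sum_{i\neq j}\rho(f_i),\qquad\sum_i\varepsilon_i\,(f_i)_\sharp F_i=0 .
\]
The second identity says that the labels of the $f_i$ are compatible, and \eqref{F2} follows. Now apply Theorem \ref{round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a filling $T$ of $\Gamma$ and $\varepsilon>0$, and take $G=\Z_p$. Put $t_v(F):=T\cdot(hF+v)\in\Z_p$ and $z_v:=\delta t_v$. By Theorem \ref{deform}, there are $h>0$ and a Borel set $V\subset[0,h)^n$ of measure at least $h^n/2$ with the following properties. The map $v\mapsto t_v$ is Borel and takes finitely many values on $V$, and for $v\in V$ we can write $T-T_{h,v}=R+\partial S$ with $R\in\Rc_m$ and $\M(R)<\varepsilon$.

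Let $X$ be a filling of $z_v$. Dilate $X^*$ by $h$, translate it by $v$, and add $R$. This gives a filling of $\Gamma$, so that
\[
h^m\tau(z_v)\geq\Ar^p(\Gamma)-\varepsilon\qquad\text{for }v\in V.
\]
Apply Theorem \ref{lattice} to each value of $z_v$. We get finitely many spheres $\sigma_i$ in the $k$-skeleton and Borel functions $\lambda_i\geq0$ vanishing outside $V$, such that $t_v([\sigma_i])\neq0$ when $\lambda_i(v)>0$ and, for $v\in V$,
\[
\sum_i\lambda_i(v)N(\sigma_i,F)\leq1,\qquad\sum_i\lambda_i(v)\geq C^{-1}h^{-m}\big(\Ar^p(\Gamma)-\varepsilon\big).
\]
The $k$-skeleton of the grid $h\Z^n$ has measure $\binom nkh^k$ in every cube $x-[0,h)^n$. Hence $\sum_i\lambda_i*\|h\sigma_i\|\leq\binom nkh^k$ everywhere. The spheres $h\sigma_i$, with the functions $\binom nk^{-1}h^{-k}\lambda_i$, therefore form a packing for $\Gamma$. Its total weight is at least $C^{-1}(\Ar^p(\Gamma)-\varepsilon)$. Let $\varepsilon\to0$ and recall Proposition \ref{weak}.
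\end{proof}

It remains to prove Theorem \ref{round}. From \cite{You18} we take the plan of building the filling scale by scale, and of paying only for a family of bad cubes which satisfies a packing estimate. Randomly translated grids come from \cite{FF60} and \cite{Wh99a}, and random thresholds are standard in the rounding of linear programs. The two main ingredients are a subadditive cubic quantity which counts junctions (Lemma \ref{cubic}) and a count of columns (Lemma \ref{columns}).

\subsection{Light and heavy rectangles.}
Fix $u$ as in Theorem \ref{round}, and let $a(F):=\inf_gu(F,g)$. In a relation, all labels but one can be prescribed freely. So \eqref{F2} gives
\begin{equation}\label{triangle}
a(F_j)\leq\sum_{i\neq j}a(F_i).
\end{equation}
Splitting repeatedly, with all labels zero, we also get
\begin{equation}\label{unit}
a(F)\leq u(F,0)\leq\sum_{\text{unit $k$-cells }F'\subset F}u(F',0).
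\end{equation}

Let $\eta\in[\frac1{4n},\frac1{2n}]$ be a threshold, to be chosen later. Call $F$ \emph{light} if $a(F)<\eta$, and \emph{heavy} otherwise. By \eqref{F1}, a light $F$ has a unique label $x(F)\in G$ with $u(F,x(F))<\eta$.

\begin{lemma}\label{light}
If all the members of a relation are light, the labels $x(F_i)$ are compatible.
\end{lemma}

\begin{proof}
Let $g$ be the label of $F_1$ which is compatible with the $x(F_i)$, $i\neq1$. By \eqref{F2}, $u(F_1,g)+u(F_1,x(F_1))<(2k+2)\eta\leq1$. So $g=x(F_1)$ by \eqref{F1}.
\end{proof}

A \emph{bisection} is a splitting into two congruent halves. The bisection of a $k$-rectangle $F$ is \emph{regular} if either $F$ and both halves are light, or $F$ and exactly one half are heavy. A $(k+1)$-rectangle is \emph{regular} if it has zero or two heavy facets. These are the patterns that arise when the heavy rectangles are those crossed by one generic $m$-plane.

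To measure irregularity, let $\phi(t):=t-t^2/8$ on $[0,2]$. Consider a bisection of $F$, and let $a,a',a''$ be the values of $a(\cdot)$ on $F$ and on its halves. Its \emph{deficit} is $D:=\phi(a')+\phi(a'')-\phi(a)$. Since $a\leq a'+a''$ and $\phi'\geq\frac12$,
\begin{equation}\label{deficit}
D\geq\tfrac14a'a''+\tfrac12(a'+a''-a)\geq0 .
\end{equation}
Let $e_j$ denote the $j$-th elementary symmetric polynomial of a list of numbers. For a $(k+1)$-rectangle $Q$ with facets $F_i$, set
\[
e(Q):=e_3\big(a(F_1),\dots,a(F_{2k+2})\big).
\]

\begin{lemma}\label{cubic}
Let $\eta$ be uniformly distributed in $[\frac1{4n},\frac1{2n}]$.
\begin{itemize}
\item[$(i)$] A bisection with deficit $D$ is irregular with probability at most $CD$.
\item[$(ii)$] A $(k+1)$-rectangle $Q$ is irregular with probability at most $Ce(Q)$.
\item[$(iii)$] If $Q$ is bisected into $Q'$ and $Q''$, then $e(Q')+e(Q'')\leq e(Q)+C\sum D$, where the sum runs over the $2k$ facets of $Q$ which get bisected.
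\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $a'\geq a''$. Irregularity requires that $\eta\leq a''$ or that $\eta$ lie between $a$ and $a'$. By \eqref{triangle}, these values of $\eta$ form a set of length at most $2a''$. It meets the range of $\eta$ only if $a'\geq\frac1{8n}$. So the probability is at most $Ca'a''$, and \eqref{deficit} applies.

$(ii)$ Let $a_1\geq a_2\geq\dots$ be the values on the facets. Irregularity means that $a_2<\eta\leq a_1$ or $\eta\leq a_3$. By \eqref{triangle}, this set has length at most $(2k+1)a_3$. If it meets the range of $\eta$, then $a_1\geq\frac1{4n}$, and $a_2\geq a_1/(2k+1)$ again by \eqref{triangle}. So the probability is at most $Ca_1a_2a_3$.

$(iii)$ Replacing one entry $a$ of a list by two entries $a',a''$ increases $e_3$ by
\[
(a'+a''-a)\,e_2(\text{other entries})+a'a''\,e_1(\text{other entries}).
\]
Do this successively for the bisected facets. All entries are at most $1$, so by \eqref{deficit} the final list $S$ satisfies $e_3(S)\leq e(Q)+C\sum D$. Let $b$ be the value of $a(\cdot)$ on the common facet of $Q'$ and $Q''$. Then $S$ is the concatenation of the lists $S'$ and $S''$ of the values on the other facets of $Q'$ and $Q''$. By \eqref{triangle}, $b\leq e_1(S')$ and $b\leq e_1(S'')$. Therefore
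\begin{align*}
e(Q')+e(Q'')&=e_3(S')+b\,e_2(S')+b\,e_2(S'')+e_3(S'')\\
&\leq e_3(S')+e_2(S')e_1(S'')+e_1(S')e_2(S'')+e_3(S'')=e_3(S).\qedhere
\end{align*}
\end{proof}

\subsection{Counting the bad cubes.}
Given a shift $\omega\in\Z^n$ and a multi-index $\alpha\in\{0,1,2,\dots\}^n$, let $\Gr_\alpha$ be the grid with vertex set $\omega+\prod_i2^{\alpha_i}\Z$. We write $\alpha-\mathbf i$ for the multi-index obtained by lowering $\alpha_i$ by one.

Let $M\geq2$ be a power of $2$, to be fixed in terms of $n$, and let $L:=M^2$. Denote by $\alpha^s$ the multi-index with $2^{\alpha_i}=L^s$ for all $i$, and by $\Gr^s$ the corresponding grid. For an integer $s\geq1$, let $\Lambda_s$ be the set of $\alpha$ with $\alpha^{s-1}\leq\alpha\leq\alpha^s$ in each coordinate.

A closed $n$-cube $K$ of $\Gr^s$ is \emph{good} if the following hold for every $\alpha\in\Lambda_s$:
\begin{itemize}
\item every $(k+1)$-cell of $\Gr_\alpha$ contained in $K$ is regular;
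\item if $\alpha-\mathbf i\in\Lambda_s$, every bisection of a $k$-cell of $\Gr_\alpha$ contained in $K$ into two cells of $\Gr_{\alpha-\mathbf i}$ is regular.
\end{itemize}
Let $\Bad_s$ be the set of the other $n$-cubes of $\Gr^s$.

\begin{proposition}\label{carleson}
There are an integer $s_*\geq1$, a shift $\omega$ and a threshold $\eta$ such that all $k$-cells of $\Gr^{s_*}$ are light and
\[
\sum_{s=1}^{s_*}L^{sm}\,\#\Bad_s\leq C(n,L)\,|u| .
\]
\end{proposition}

\begin{proof}
Say that a rectangle has \emph{shape} $\alpha$ if its $i$-th side has length $2^{\alpha_i}$ for each $i$ in its direction. Summing over all the $k$-rectangles $F$ and $(k+1)$-rectangles $Q$ of shape $\alpha$, in all positions, define
\[
\Phi(\alpha):=\sum_F\frac{\phi(a(F))}{\Ha^k(F)},\qquad\Psi(\alpha):=\sum_Q\frac{e(Q)}{\Ha^{k+1}(Q)} .
\]
By \eqref{unit}, and since $e(Q)\leq C\sum_ia(F_i)$,
\begin{equation}\label{apriori}
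\Phi(\alpha)\leq|u|,\qquad\Psi(\alpha)\leq C\,2^{-\min_j\alpha_j}|u| .
\end{equation}
Each rectangle of shape $\alpha-\mathbf i$ whose direction contains $i$ is a half of exactly two rectangles of shape $\alpha$. Hence
\begin{equation}\label{dPhi}
\Phi(\alpha-\mathbf i)-\Phi(\alpha)=\sum_F\frac{D_i(F)}{\Ha^k(F)}\geq0,
\end{equation}
where $F$ runs over the $k$-rectangles of shape $\alpha$ whose direction contains $i$, and $D_i(F)$ is the deficit of the bisection of the $i$-th side. In the same way, summing Lemma \ref{cubic}$(iii)$ gives
\begin{equation}\label{dPsi}
\Psi(\alpha-\mathbf i)\leq\Psi(\alpha)+C\,2^{-\min_j\alpha_j}\big(\Phi(\alpha-\mathbf i)-\Phi(\alpha)\big).
\end{equation}

Put $d_s:=\Phi(\alpha^{s-1})-\Phi(\alpha^s)\geq0$, so that $\sum_sd_s\leq|u|$. For $\alpha\in\Lambda_s$, lower one coordinate at a time from $\alpha^s$ to $\alpha$. By \eqref{dPsi}, $\Psi(\alpha)\leq\Psi(\alpha^s)+CL^{1-s}d_s$. As $\Psi(\alpha^t)\to0$ by \eqref{apriori}, iteration yields
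\begin{equation}\label{Psi}
\Psi(\alpha)\leq C\sum_{t\geq s}L^{1-t}d_t\qquad\text{for }\alpha\in\Lambda_s .
\end{equation}

Now choose $\eta$ and $\omega\in\{0,\dots,L^{s_*}-1\}^n$ independently and uniformly. Let $s\leq s_*$ and $\alpha\in\Lambda_s$. A rectangle of shape $\alpha$ is a cell of $\Gr_\alpha$ with probability $\prod_i2^{-\alpha_i}$. This is at most $L^{(1-s)m}/\Ha^k(F)$ for a $k$-rectangle $F$, and at most $L^{(1-s)(m-1)}/\Ha^{k+1}(Q)$ for a $(k+1)$-rectangle $Q$.

By Lemma \ref{cubic}$(i)$ and \eqref{dPhi}, the expected number of irregular bisections from $\Gr_\alpha$ to $\Gr_{\alpha-\mathbf i}$, with $\alpha-\mathbf i\in\Lambda_s$, is therefore at most $CL^{(1-s)m}d_s$. By Lemma \ref{cubic}$(ii)$ and \eqref{Psi}, the expected number of irregular $(k+1)$-cells of $\Gr_\alpha$ is at most $CL^{(1-s)m}\sum_{t\geq s}L^{s-t}d_t$. Each cell lies in at most $2^n$ cubes of $\Gr^s$. Thus
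\[
\mathbb E\sum_{s=1}^{s_*}L^{sm}\,\#\Bad_s\leq C(n,L)\sum_{s\geq1}\sum_{t\geq s}L^{s-t}d_t\leq C(n,L)\,|u|,
\]
uniformly in $s_*$. By \eqref{apriori}, the expected number of heavy $k$-cells of $\Gr^{s_*}$ is at most $CL^{-s_*m}|u|$, which is less than $\frac12$ for large $s_*$. Markov's inequality concludes the proof.
\end{proof}

From now on $s_*$, $\omega$ and $\eta$ are as in Proposition \ref{carleson}. We will repeatedly use the following property of a good cube $K$ of $\Gr^s$.
\begin{itemize}
\item[$(\star)$] For $\alpha\in\Lambda_s$, each affine $k$-plane contains at most one heavy $k$-cell of $\Gr_\alpha$ lying in $K$.
\end{itemize}
Indeed, these cells arise from a single rectangle, the section of $K$ by the plane, through regular bisections.

\subsection{Proof of the rounding theorem.}
Let $Y$ be a union of closed $n$-cells of $\Gr_\alpha$. A \emph{potential} on $Y$ is a $G$-valued function $\xi$ on the $k$-cells of $\Gr_\alpha$ in $Y$ such that $\xi(F)=x(F)$ whenever $F$ is light. It is \emph{exact} on $Y$ if $\delta\xi=z$ on all $(k+1)$-cells in $Y$. By Lemma \ref{light}, a potential is exact on every $n$-cell which has no heavy $k$-face.

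\begin{lemma}\label{refine}
Let $\alpha,\beta\in\Lambda_s$ with $\beta\leq\alpha$. Let $Y$ be a union of $n$-cells of $\Gr_\alpha$, each contained in a good cube of $\Gr^s$, and let $\xi$ be an exact potential on $Y$. Then there is an exact potential $\xi'$ on $Y$ for the grid $\Gr_\beta$, whose sum over each $k$-cell $F$ of $\Gr_\alpha$ in $Y$ equals $\xi(F)$.
\end{lemma}

\begin{proof}
It suffices to treat $\beta=\alpha-\mathbf i$. Each cell of $\Gr_\beta$ is an old cell, a half of an old cell, or the middle section of an old cell of one dimension more.

On old $k$-cells put $\xi'=\xi$. If $F$ is bisected, put $\xi'=x$ on its light halves. If there is a heavy half, define $\xi'$ on it so that the two values add up to $\xi(F)$. If there is none, $F$ is light by regularity, and the values add up to $\xi(F)$ by Lemma \ref{light}.

Next, let $F$ be the middle section of an old $(k+1)$-cell $Q$, with halves $Q'$ and $Q''$. Define $\xi'(F)$ by the equation $\delta\xi'(Q')=z(Q')$. Since $\delta\xi(Q)=z(Q)$, also $\delta\xi'(Q'')=z(Q'')$. Suppose that $F$ is light. By the regularity of $Q$ and of the bisections, $Q'$ and $Q''$ have at most two heavy facets in total. Each has zero or two, so one of them has none. Lemma \ref{light}, applied to that half, gives $\xi'(F)=x(F)$. Hence $\xi'$ is a potential.

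The cocycle $\delta\xi'-z$ vanishes on old $(k+1)$-cells and on their halves. The middle section of an old $(k+2)$-cell is a facet of one of its halves, and all the other facets of that half are of these two types. So the cocycle vanishes on the middle section too.
\end{proof}

Exactness thus propagates through good cubes at no cost. The next lemma restores it where it has been lost. It uses the intermediate grid $\Gr^{s-1/2}$, which divides a cube of $\Gr^s$ into $M^n$ \emph{intermediate cubes}.

\begin{lemma}\label{columns}
Let $K$ be a good cube of $\Gr^s$. With at most $CM^{m-1}$ exceptions, each intermediate cube in $K$ admits an exact potential.
\end{lemma}

\begin{proof}
Fix a set $J$ of $k$ coordinates. Divide each side of $K$ outside $J$ into $M$ equal parts, and leave the sides in $J$ undivided. This cuts $K$ into $M^m$ \emph{$J$-columns}, which are $n$-cells of a grid $\Gr_\alpha$ with $\alpha\in\Lambda_s$. Call a column \emph{clean} if all its heavy $k$-faces have direction $J$.

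On a $k$-face of direction $J'\neq J$, some coordinate in $J$ is constant, and it takes one of only two values. So these faces, over all columns, lie in at most $CM^{m-1}$ planes. By $(\star)$, at most $CM^{m-1}$ of the $J$-columns are not clean.

We claim that a clean column $B$ admits an exact potential. Write $B=B_J\times B'$, where $B'$ is an $m$-cube. The faces of direction $J$ are $B_J\times\{v\}$, with $v$ a vertex of $B'$. If they are all light there is nothing to prove. Otherwise they are all heavy, by the regularity of $B_J\times b$ for each edge $b$ of $B'$. Take any potential $\xi$ on $B$ and put $w:=z-\delta\xi$. By Lemma \ref{light}, $w$ vanishes on the $(k+1)$-faces whose direction does not contain $J$. Since $\delta w=0$, it follows that $b\mapsto w(B_J\times b)$ is a $1$-cocycle on $B'$. It is therefore the coboundary of a function $\gamma$ on the vertices. Adding $(-1)^k\gamma(v)$ to $\xi(B_J\times\{v\})$ makes $\xi$ exact, which proves the claim.

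By Lemma \ref{refine}, every intermediate cube in a clean column admits an exact potential. So does every intermediate cube without heavy faces. Any other intermediate cube has a heavy face $F$, of some direction $J$, and lies in a $J$-column $B$ which is not clean. The pair $(B,F)$ determines the cube. The face $F$ lies in one of the $2^m$ faces of $B$ of direction $J$, and by $(\star)$ each of these contains at most one such $F$. Summing over $J$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{round}]
\emph{Step 1: one potential for each scale.} We construct potentials $\xi_s$ on the whole grid $\Gr^s$, for $s=s_*,\dots,0$. Let $\Df_s$ be the set of $n$-cubes of $\Gr^s$ on which $\xi_s$ is not exact. We start from $\xi_{s_*}=x$, for which $\Df_{s_*}=\emptyset$.

Given $\xi_s$, let $Y_s$ be the union of the cubes of $\Gr^s$ not in $\Df_s\cup\Bad_s$. On $Y_s$, let $\xi_{s-1}$ be the refinement of $\xi_s$ given by Lemma \ref{refine}. In each $K\in\Df_s\setminus\Bad_s$, choose an exact potential on every non-exceptional intermediate cube by Lemma \ref{columns}, and refine it to $\Gr^{s-1}$. Use these refinements to define $\xi_{s-1}$ on the cells not contained in $Y_s$, choosing any one of them if several are available. On the remaining cells, use $x$ if the cell is light and an arbitrary value if it is heavy.

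No cube of $\Df_{s-1}$ lies in $Y_s$, and each cube of $\Bad_s$ contains at most $L^n$ of them. A cube of $\Df_{s-1}$ inside $K\in\Df_s\setminus\Bad_s$ is of one of the following types.
\begin{itemize}
\item It lies in an exceptional intermediate cube, and it has a heavy face. By $(\star)$, each intermediate cube contains at most $CM^m$ heavy cells of $\Gr^{s-1}$. So there are at most $CM^{m-1}M^m=CL^m/M$ cubes of this type.
\item It lies in a non-exceptional intermediate cube $K'$. Then it has a heavy face contained in $\partial K'$, because on all other cells of $K'$ the potential $\xi_{s-1}$ agrees with the exact one chosen for $K'$. Such faces lie in $n(M+1)$ hyperplanes, each of which contains at most $CL^{m-1}$ of them by $(\star)$. So there are at most $CML^{m-1}=CL^m/M$ cubes of this type.
\end{itemize}
Hence
\[
\#\Df_{s-1}\leq\frac{C_0}{M}L^m\,\#\Df_s+L^n\,\#\Bad_s,
\]
where $C_0$ depends only on $n$. We fix $M$ as the least power of $2$ with $M\geq\max\{2,2C_0\}$, so that $L$ also depends only on $n$. Multiplying by $L^{(s-1)m}$, summing over $s$, and using Proposition \ref{carleson}, we obtain
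\begin{equation}\label{total}
\sum_{s=0}^{s_*}L^{sm}\,\#\Df_s+\sum_{s=1}^{s_*}L^{sm}\,\#\Bad_s\leq C|u| .
\end{equation}

\emph{Step 2: passing between grids.} Let $\mathsf R$ be the restriction of cochains from $\Gr^{s-1}$ to $\Gr^s$, dual to subdivision. In each coordinate, stretch the first of the $L$ subintervals of a coarse interval onto the whole interval, and collapse the others to its right endpoint. The product is a cellular map from $\Gr^{s-1}$ to $\Gr^s$. Let $\mathsf P$ be the induced pull-back of cochains. Both $\mathsf R$ and $\mathsf P$ commute with $\delta$. Each coarse $k$-cell is the image of exactly $L^m$ fine ones, so
\begin{equation}\label{prolong}
|\mathsf Py|=L^m|y|\qquad\text{for every $k$-cochain }y .
\end{equation}
The cellular map sends each fine cell into the smallest coarse cell containing it. By the acyclic carrier theorem, its composition with subdivision is chain homotopic to the identity within these coarse cells. Dually, there is an operator $\mathsf H$ on the cochains of $\Gr^{s-1}$ such that
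\begin{equation}\label{homotopy}
w=\mathsf P\mathsf Rw+\delta\mathsf Hw\quad\text{for every cocycle }w,\qquad|\mathsf Hw|\leq C|w| .
\end{equation}

\emph{Step 3: the filling.} On $\Gr^s$ define $w_s:=z-\delta\xi_s$ and, for $s\geq1$, $y_s:=\xi_s-\mathsf R\xi_{s-1}$. Then $w_{s_*}=0$, and $y_s$ vanishes on $Y_s$. Therefore
\begin{equation}\label{supports}
|w_s|\leq C\,\#\Df_s,\qquad|y_s|\leq C(\#\Df_s+\#\Bad_s).
\end{equation}
Since $\mathsf Rw_{s-1}=w_s+\delta y_s$, formula \eqref{homotopy} gives $w_{s-1}=\mathsf Pw_s+\delta(\mathsf Py_s+\mathsf Hw_{s-1})$. Iterating, we find that $z=\delta X$, where
\[
X:=\xi_0+\sum_{s=1}^{s_*}\mathsf P^{s-1}\big(\mathsf Py_s+\mathsf Hw_{s-1}\big).
\]
A unit cell with $u(F,0)<\eta$ is light and has $x(F)=0$, so $|\xi_0|\leq4n|u|$. By \eqref{prolong}, \eqref{homotopy}, \eqref{supports} and \eqref{total}, the other terms are supported on at most $C|u|$ cells in total. Hence $|X|\leq C|u|$.
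\end{proof}

\subsection{Concluding remarks.}
In a general simplicial complex, it is NP-hard to approximate the smallest cycle in a homology class modulo $2$ within any constant factor \cite{CF11}. For fillings in the lattice, Theorem \ref{round} gives a constant factor, because the constraints \eqref{F1} and \eqref{F2} involve only rectangles.

\begin{corollary}\label{algo}
Fix $n$ and a finite group $G$. Let $z$ have a filling, and let it vanish on the unit cells which do not meet the interior of $B=[0,r]^n$. There is a linear program of size polynomial in $r$ whose value $\lambda$ satisfies $\lambda\leq\tau(z)\leq C(n)\lambda$.
\end{corollary}

\begin{proof}
Take variables $u(F,g)\in[0,1]$ for the $k$-rectangles $F\subset B$. Impose \eqref{F1}, \eqref{F2} for the relations in $B$, and $u(F,0)=0$ for $F\subset\partial B$. Minimize the weight. Projecting $X^*$ onto $[\frac12,r-\frac12]^n$ shows that some optimal filling $X$ vanishes on the cells which do not meet the interior of $B$. Hence $\lambda\leq\tau(z)$.

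Conversely, let $\pi$ be the nearest point projection onto $B$. Extend a feasible $u$ by setting $u(F,g):=u(\pi(F),g)$ if $\pi(F)$ has dimension $k$. Otherwise set $u(F,0):=0$ and $u(F,g):=1$ for $g\neq0$. The weight is unchanged, \eqref{F1} holds, and $z(Q)=z(\pi_\sharp Q)$ for every $Q$. If $\pi$ maps a relation to a relation, \eqref{F2} is inherited. If not, then $z(Q)=0$ and all the members collapse, except possibly two which have the same image and opposite signs. In that case \eqref{F2} follows from \eqref{F1} and $u\leq1$. Theorem \ref{round} gives $\tau(z)\leq C\lambda$.
\end{proof}

\begin{remark}
Take $k=1$ and $G=\Z_2$, and give the edges of $\Z^n$ signs, finitely many of them negative. Theorem \ref{lattice} says that the least number of unsatisfied bonds of a spin configuration is at most $C(n)$ times the largest fractional packing of loops with an odd number of negative edges.
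\end{remark}

\begin{remark}
The proof of Theorem \ref{round} contains the lattice form of Theorem \ref{young}, from which the general form is deduced in \cite{You18}. Let $A$ be a finitely supported $\Z_q$-valued $k$-cocycle, and let $\tilde A$ be a representative with entries in $[-\frac q2,\frac q2]$. Take $G=\Z$ and $z=\delta\tilde A/q$. Set $u(F,g)=0$ if $\tilde A(F)=qg$, and $u(F,g)=1$ otherwise, so that $|u|=|A|$.

For a potential $\xi$, the cochain $\tilde A-q\xi$ vanishes on light cells, and $\xi$ is exact when this cochain is closed. Lemma \ref{refine} only copies its nonzero values, up to sign. In a clean column it takes a single value on the heavy faces, which we may choose in $[-\frac q2,\frac q2]$. We make the same choice for the arbitrary values in Step 1. Then $\xi_0$, $w_s$ and $y_s$ have entries bounded by $C$, and Step 3 gives $\sum_F|X(F)|\leq C|A|$. Thus $\tilde A-qX$ is an integral cocycle congruent to $A$, of $\ell^1$-norm at most $Cq|A|$.
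\end{remark}

The argument makes no attempt to optimize $C(n)$, and the spheres it produces may be singular. We do not know whether Theorem \ref{main} remains true when packings are required to consist of round spheres.

\end{document}
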